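\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\uQ}{\underline{Q}}
\newcommand{\Lb}{L^{\mathfrak b}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Extended $Q\widetilde{Q}$-systems]{Extended $Q\widetilde{Q}$-systems for twisted and untwisted quantum affine algebras}
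\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that simple modules satisfy the $Q\widetilde Q$-system extended along the whole Weyl group, for all twisted and untwisted quantum affine algebras and for the quantum affinizations of all symmetrizable Kac--Moody algebras. The proof shows that the reflections of Frenkel and Hernandez take simple $q$-characters to simple $q$-characters. We also prove the conjecture of Geiss, Hernandez and Leclerc that all cluster monomials generated from these relations are classes of simple modules.
\end{abstract}

\maketitle

\section{Introduction}

This paper is motivated by the $Q\widetilde Q$-system, a family of quantum Wronskian relations which links the spectra of quantum KdV Hamiltonians with affine opers. E.~Frenkel and D.~Hernandez \cite{FH1} realized it in the Grothendieck ring of the category $\cO$ of the Borel subalgebra of an untwisted quantum affine algebra. K.~Wang \cite{W} established it for twisted quantum affine algebras. In both cases there is one relation for each node $i$ of the Dynkin diagram.

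These relations are the first layer of a larger system, which has one relation for each pair $(w,i)$ such that $w$ is in the Weyl group and $ws_i>w$. Frenkel and Hernandez \cite{FH2,FH3} solved this extended system in formal power series. They conjectured that the solutions are $q$-characters of simple modules, either of Borel subalgebras or of shifted quantum affine algebras. D.~Hernandez and A.~Negu\c{t} \cite{HN} compared these two settings. For all symmetrizable Kac--Moody algebras, they proved the relations with $w=e$ and conjectured the others.

In simply-laced finite type, the conjecture was proved by J.~Kamnitzer, A.~Labelle, A.~Leroux-Lapierre, T.~Pinet and A.~Weekes \cite{KLLPW}, using truncated shifted Yangians. The folding theorem of Negu\c{t} and Wang \cite{NW}, which followed the classical cases treated by R.~Fujita and F.~Qin \cite{FQ}, carries this result to twisted shifted algebras. To our knowledge, the types $B,C,F,G$ and the Kac--Moody types have remained open, and the twisted Borel category of \cite{W} has not been treated.

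A stronger conjecture is due to C.~Geiss, D.~Hernandez and B.~Leclerc \cite{GHL1,GHL2}. The extended $Q\widetilde Q$-relations are exchange relations of a cluster algebra, and they conjecture that all its cluster monomials are classes of simple modules. This is recorded as open in \cite{GHL2}, including in simply-laced types.

The present paper proves both conjectures. Its results are:
\begin{itemize}
\item For every symmetrizable Kac--Moody algebra, the reflection $\Theta_i$ sends the $q$-character of any simple module which is integrable at the node $i$ to the $q$-character of a simple module (Theorem~\ref{reflection}).
\item In the same generality, the extended $Q\widetilde Q$-system is solved by simple modules (Theorem~\ref{QQ}). The extended $TQ$-relations follow (Theorem~\ref{TQ}).
\item In every finite type, all cluster monomials are classes of simple modules (Theorem~\ref{cluster}).
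\item For twisted types, the extended system holds in the Borel category $\cO$, with explicit normalizing factors (Corollary~\ref{twistedQQ}). The theorem of \cite{W} is the case $w=e$. The folding conjecture of \cite[Section~4.5]{W} is obtained along the way.
\end{itemize}

Our method is to decompose the Drinfeld currents according to their spectral support. This decomposition is familiar from \cite{MY}, and the resulting grading is the one used by Negu\c{t} \cite{N}. It shows that a truncated $q$-character depends only on the zeros and poles of the highest $\ell$-weight inside the region of truncation. It also shows that certain extreme parts of a simple module are again simple. Our use of the latter fact is modelled on the crystal operators for quiver Hecke algebras \cite{LV}. Approximating a module by sending spectral parameters to infinity is an idea taken from \cite{HJ,HL2}. For cluster monomials, the starting point is the theorem of M.~Kashiwara, M.~Kim, S.-j.~Oh and E.~Park \cite{KKOP} on finite-dimensional modules.

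The paper is arranged as follows.

In Section~\ref{seclocal}, we introduce local modules and prove their basic properties.

In Section~\ref{secrefl}, we prove the reflection theorem.

In Section~\ref{secQQ}, we formulate and prove the extended $Q\widetilde Q$-systems.

In Section~\ref{seccluster}, we treat cluster monomials.

In Section~\ref{sectwisted}, we pass to Borel subalgebras and to twisted types.

In Appendix~\ref{app}, we carry out a calculation in rank two.

\section{Shifted quantum affine algebras and local modules}\label{seclocal}

In this section we recall the simple modules of shifted quantum affine algebras. We then refine their $q$-characters and study truncations.

\subsection{Generators and relations}
Let $\g$ be the Kac--Moody algebra of a symmetrizable Cartan matrix $(c_{ij})_{i,j\in I}$. Choose positive integers $d_i$ such that $b_{ij}=d_ic_{ij}$ is symmetric. The simple roots $\alpha_i$ are linearly independent, and $\langle\alpha_j,\alpha_i^\vee\rangle=c_{ij}$. We write $\varpi_i$ for the fundamental weights, $\Delta_\pm$ for the positive and negative roots, and $W$ for the Weyl group. Let $q\in\C^*$ be not a root of unity. We fix $\log q$ and put $q_i=q^{d_i}$.

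The elements of $X=I\times\C^*$ are called points, and $X_i=\{i\}\times\C^*$. An $\ell$-weight is a Laurent monomial $\psi=[\lambda]\prod_{p\in X}\Psi_p^{\nu_p}$, where $\lambda$ is a weight of $\g$. Its components are the rational functions
\[
\psi_j(z)=q_j^{\langle\lambda,\alpha_j^\vee\rangle}\prod_{a\in\C^*}(1-a/z)^{\nu_{(j,a)}}.
\]
We say that $\psi$ has a zero at $p$ if $\nu_p>0$, and a pole if $\nu_p<0$. Put
\[
Y_{i,a}=[\varpi_i]\frac{\Psi_{i,aq_i^{-1}}}{\Psi_{i,aq_i}},\qquad
A_{i,a}=[\alpha_i]\prod_{j\in I}\frac{\Psi_{j,aq^{-b_{ij}}}}{\Psi_{j,aq^{b_{ij}}}}.
\]
The $j$th component of $A_{i,a}$ is $g_{ji}(z,a)=(q^{b_{ij}}z-a)/(z-q^{b_{ij}}a)$.

For each $\psi$, there is a simple module $L(\psi)$ of highest $\ell$-weight $\psi$ over a shifted quantum affine algebra, and its weight spaces are finite-dimensional. See \cite{H2} for finite type and \cite{HN} in general. The currents $\phi_j^\pm(z)$ commute, and act on the highest weight vector $v_0$ by the expansions of $\psi_j$ at $\infty$ and at $0$. The only other relations that we use are
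\begin{equation}\label{rel}
\begin{split}
\phi_j^\pm(z)x_i^{\epsilon}(w)&=g_{ji}(z,w)^{\epsilon}\,x_i^{\epsilon}(w)\phi_j^\pm(z)\qquad(\epsilon=\pm),\\
[x_i^+(z),x_j^-(w)]&=\delta_{ij}\,\delta(z/w)\,\frac{\phi_i^+(z)-\phi_i^-(z)}{q_i-q_i^{-1}}.
\end{split}
\end{equation}
Thus $L(\psi)$ is also the simple quotient of the Verma module for the algebra defined by these relations alone. If $\xi$ is a product of $Y_{i,a}$'s, then $L(\xi)$ is an integrable module of the unshifted algebra \cite{H1}. In particular, its set of weights is then $W$-invariant.

The $q$-characters lie in the ring $\cE$ of formal $\Z$-linear combinations of $\ell$-weights which have finitely many terms of each weight, and whose weights lie in finitely many cones $\lambda-\sum_i\N\alpha_i$. The usual character $\chi$ is obtained by setting all $\Psi_p=1$.

\subsection{Local modules}
Let $(e_p)$ be the standard basis of $\Z^{(X)}$. For $\bv\in\Z^{(X)}$, write $A^{-\bv}=\prod A_p^{-v_p}$ and $|\bv|_i=\sum_{p\in X_i}v_p$. We also write $t^\bv=\prod t_p^{v_p}$, where the $t_p$ are formal variables.

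\begin{definition}\label{deflocal}
Let $R\subset X$. An \emph{$R$-module of type $\psi$} is a graded space $V=\bigoplus_{\bv\in\N^{(X)}}V_\bv$ with finite-dimensional components, equipped with the following operators:
\begin{itemize}
\item commuting operators $\phi_j(z)$, rational in $z$, which preserve each $V_\bv$ and have there the single eigenvalue $(\psi A^{-\bv})_j(z)$;
\item for $p=(i,a)\in R$, operators $E_p(f)$ and $F_p(f)$ of degrees $-e_p$ and $e_p$. They are linear in the holomorphic germ $f$ at $a$, and on each $V_\bv$ they depend only on a finite jet of $f$.
\end{itemize}
We require
\begin{equation}\label{locrel}
\begin{gathered}
\phi_j(z)E_p(f)=E_p(g_{ji}(z,\cdot)f)\phi_j(z),\qquad
\phi_j(z)F_p(f)=F_p(g_{ji}(z,\cdot)^{-1}f)\phi_j(z),\\
[E_p(f),F_{p'}(h)]=\delta_{pp'}\operatorname*{Res}_{z=a}f(z)h(z)\phi_i(z)\frac{dz}{z}.
\end{gathered}
\end{equation}
Submodules are understood to be graded.
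\end{definition}

\begin{proposition}\label{local}
$L(\psi)$ is naturally a simple $X$-module of type $\psi$.
\end{proposition}

\begin{proof}
For a Laurent polynomial $f=\sum f_rz^r$, put $x_i^\pm(f)=\sum f_rx^\pm_{i,r}$. The rule $x_j^\pm(f)\mapsto\mp\delta_{ij}x_j^\pm(z^rf)$, $\phi_j^\pm\mapsto0$ defines a derivation of the algebra \eqref{rel}. It induces an operator $P_{i,r}$ on the Verma module which kills $v_0$. If $N$ is the maximal submodule, then $N+P_{i,r}N$ is again a proper submodule. So $P_{i,r}$ acts on $L(\psi)$.

A weight space is a quotient of a sum of Laurent polynomial rings, through
\[
f_1(z_1)\cdots f_n(z_n)\mapsto x^-_{i_1}(f_1)\cdots x^-_{i_n}(f_n)v_0 .
\]
Here $P_{i,r}$ is multiplication by $\sum_{i_k=i}z_k^r$. The joint generalized eigenspaces of the $P_{i,r}$ are therefore indexed by multisets $\bv\in\N^{(X)}$, which gives the grading. The currents $\phi_j^\pm(z)$ are the two expansions of multiplication by $\psi_j(z)\prod_kg_{ji_k}(z,z_k)^{-1}$, which gives $\phi_j(z)$.

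On a given weight space, the $f$ with $x_i^\pm(f)=0$ form an ideal of finite codimension, as one sees by commuting with $P_{i,1}$ and $P_{i,-1}$. Hence $x_i^\pm(f)$ is a finite sum of components, each depending on a jet of $f$ at one point $a$. By the commutation relations with the $P_{j,r}$, such a component has degree $\mp e_{(i,a)}$. These components are $E_{(i,a)}(f)$ and, after rescaling, $F_{(i,a)}(f)$. Now \eqref{locrel} follows from \eqref{rel} by polynomial interpolation and the residue theorem. Simplicity holds because the $x^\pm_{i,r}$ are sums of local operators.
\end{proof}

\subsection{Truncated $q$-characters}
Put $\cN(\psi)=\sum_\bv\dim L(\psi)_\bv\,t^\bv$. Then $\chi_q(L(\psi))=\psi\,\cN(\psi)$ after the substitution $t_p=A_p^{-1}$. Let $L_R(\psi)$ be the sum of the $L(\psi)_\bv$ with $\supp\bv\subset R$. Its graded character $\cN_R(\psi)$ is obtained from $\cN(\psi)$ by setting $t_p=0$ for $p\notin R$.

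\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item The simple $R$-modules of type $\psi$ are the $L_R(\psi A^{-\bv})$, with degrees shifted by $\bv$.
\item The graded character of an $R$-module of type $\psi$ has a unique expansion $\sum_\bv c_\bv t^\bv\cN_R(\psi A^{-\bv})$, and $c_\bv\in\N$.
\item \emph{(Locality.)} If $\psi'/\psi$ has no pole in $R$, then $\cN_R(\psi')\le\cN_R(\psi)$ coefficientwise. If it also has no zero in $R$, then $\cN_R(\psi')=\cN_R(\psi)$.
\item Let $S\subset R$ be finite and $\mathbf m\in\N^S$. Suppose that every degree $\bv$ of $L_R(\psi)$ satisfies $\bv|_S\le\mathbf m$, with equality for some $\bv$. Then $\bigoplus_{\bv|_S=\mathbf m}L_R(\psi)_\bv$ is a simple $(R\setminus S)$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A word in the $F_p$ from degree $0$ to degree $\bv$, or in the $E_p$ from degree $\bv$ to degree $0$, involves only points of $\supp\bv$. So $L_R(\psi)$ is simple.

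Conversely, in a minimal degree $\bv$ of a simple module there is an eigenvector of the $\phi_j(z)$. It is killed by the $E_p$, and it generates the module. Two simple modules generated by such vectors $v,v'$ with the same eigenvalue are isomorphic. Indeed, the submodule of their direct sum generated by $(v,v')$ has a one-dimensional lowest component, so it projects isomorphically onto both.

(2) Uniqueness is triangularity. For existence, fix $\bu$ and argue by induction on $\sum_{\bv\le\bu}\dim V_\bv$. An eigenvector in a minimal degree $\bv\le\bu$ generates a submodule with a simple quotient as in (1), and we remove this subquotient.

(3) Let $\rho=\psi'/\psi$. On $L_R(\psi)$, replace $\phi_j$ by $\rho_j\phi_j$ and $F_{(i,a)}(h)$ by $F_{(i,a)}(\rho_ih)$. The relations \eqref{locrel} are preserved, so we get an $R$-module of type $\psi'$. Apply (2). The second assertion follows by symmetry.

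(4) Let $v\neq0$ be a homogeneous vector in this subspace. By simplicity and \eqref{locrel}, $L_R(\psi)$ is spanned by the vectors $\mathsf e\mathsf f\mathsf hv$. Here $\mathsf e$ is a word in the $E_p$, $\mathsf f$ is a word in the $F_p$, and $\mathsf h$ is a product of values of the $\phi_j$. If $\mathsf f$ involves a point of $S$, then $\mathsf f\mathsf hv=0$. Otherwise, the vector lies in our subspace only if $\mathsf e$ involves no point of $S$. So $v$ generates the subspace over $R\setminus S$.
\end{proof}

In particular, $L(\psi)$ is one-dimensional if $\psi$ has no poles.

\section{Reflections of simple modules}\label{secrefl}

In this section we fix a node $i$. We describe the restriction of a simple module to $X_i$, and we prove that the reflection $\Theta_i$ preserves simplicity.

\subsection{Strings and towers}
For $p=(i,a)$ and $k\in\Z$, write $p+k=(i,aq_i^{2k})$. The orbits $p+\Z$ are called lines, and they are ordered like $\Z$. We fix a function $n:X_i\to\Z$ with $n(p+1)=n(p)+1$.

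Given $\psi$, list its zeros and poles on each line in increasing order, with multiplicity. Read a zero as an opening bracket and a pole as a closing bracket. A matched pair $b<c$ defines a \emph{string} $(b,c]$. An unmatched pole $c$ defines a \emph{tower} $(-\infty,c]$. An unmatched zero is called \emph{free}. We call $\psi$ \emph{$i$-positive} if it has no towers, and \emph{$i$-negative} if it has no free zeros. For $b<c$, allowing $b=-\infty$, put
\[
S(b,c)=\sum_{b\le r\le c}\ \prod_{r<p\le c}t_p ,
\]
where $r$ runs over points of the line.

\begin{lemma}\label{rankone}
$\cN_{X_i}(\psi)$ is the product of the $S(b,c)$ over all strings and towers of $\psi$.
\end{lemma}

\begin{proof}
Forgetting the $\phi_j$ with $j\ne i$ reduces us to $\mathfrak{sl}_2$ with parameter $q_i$. It suffices to check the formula after truncation to a finite set $R$. By locality, we may close all towers with zeros far below $R$, and match all free zeros with poles far above $R$. Then only strings remain, and any two are nested or separated by a gap. By \cite{CP}, the simple module is the tensor product of the corresponding Kirillov--Reshetikhin modules. Their normalized $q$-characters are the $S(b,c)$.
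\end{proof}

By Lemma~\ref{basic}(2), there is an expansion
\begin{equation}\label{expansion}
\cN(\psi)=\sum_\bv c_\bv(\psi)\,t^\bv\cN_{X_i}(\psi A^{-\bv}),\qquad c_\bv(\psi)\in\N.
\end{equation}
Let $\cE_i\subset\cE$ be the subring of elements having finitely many terms with weights in each coset of $\Z\alpha_i$.

\begin{lemma}\label{towers}
We have $\chi_q(L(\psi))\in\cE_i$ if and only if $\psi$ is $i$-positive. If $\psi$ is $i$-positive (resp.\ $i$-negative) and $c_\bv(\psi)\ne0$, then $\psi A^{-\bv}$ is $i$-positive (resp.\ $i$-negative).
\end{lemma}

\begin{proof}
We first prove a bound. Suppose that $t^\bu$ occurs in $\cN(\psi)$. Let $\xi$ be a product of $K$ factors $Y_{i,a}$ such that $\psi/\xi$ has no pole in $X_i\cap\supp\bu$. We claim that
\begin{equation}\label{bound}
|\bu|_i\le K-\sum_{j\ne i}c_{ij}|\bu|_j.
\end{equation}
Multiply $\xi$ by factors $Y_{j,a}$ with $j\neq i$, so that $\psi/\xi$ has no pole at all in $\supp\bu$. To do so, join each pole of $\psi_j$ to a zero lying far below it. By locality, $t^\bu$ occurs in $\cN(\xi)$. If $\lambda$ is the weight of $\xi$, then integrability gives $s_i(\lambda-\sum_j|\bu|_j\alpha_j)\le\lambda$. This is \eqref{bound}.

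If $\psi$ is $i$-positive, take $\xi$ to be the product of the $\Psi_b/\Psi_c$ over its strings, up to a weight. Then \eqref{bound} gives $\chi_q(L(\psi))\in\cE_i$. Conversely, a tower gives infinitely many terms in one coset, by Lemma~\ref{rankone}.

Now let $c_\bv(\psi)\ne0$. Suppose that $\psi$ has $m$ towers on a line $\ell$, and that $\psi A^{-\bv}$ has $m'$. Obtain $\bu$ from $\bv$ by adding the points $p$ with $n(p)>-N$ of each of these $m'$ towers. Then $t^\bu$ occurs in $\cN(\psi)$, and $|\bu|_i=m'N+O(1)$ as $N\to\infty$. Form $\xi$ from the strings and towers of $\psi$, closing the towers on $\ell$ at level $-N$, and the other towers at fixed points outside $\supp\bv$. Then $K=mN+O(1)$, so \eqref{bound} gives $m'\le m$.

On each line, the number of free zeros minus the number of towers is $\sum_p\nu_p$. This sum is unchanged by multiplication by any $A_p$. Both remaining claims follow.
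\end{proof}

\subsection{The operator $\Theta_i$}
For $p=(i,a)$, put
\[
D_p=\Psi_p^{-1}\Psi_{p-1}^{-1}\prod_{j\ne i}\ \prod_{s=0}^{-c_{ij}-1}\Psi_{j,aq_i^{c_{ij}+2s}},\qquad
G_p=\sum_{k\ge0}[-k\alpha_i]D_{p-k}.
\]
With $u=[-\alpha_i]$, these satisfy
\begin{equation}\label{DG}
D_pA_{p-1}^{-1}=uD_{p-1},\qquad D_p=G_p-uG_{p-1}.
\end{equation}
Define
\[
\Theta_i[\lambda]=[s_i\lambda],\qquad \Theta_i\Psi_p=\Psi_pG_p\quad(p\in X_i),\qquad \Theta_i\Psi_p=\Psi_p\quad(p\notin X_i).
\]
Up to normalization, this is the reflection of \cite{FH2,FH3}. Applied coset by coset, it is a ring homomorphism from $\cE_i$ to a ring containing $\cE$, in which weights need only be bounded above within each coset of $\Z\alpha_i$.

For $\eta=[\lambda]\prod\Psi_p^{\nu_p}$, put
\[
h(\eta)=\langle\lambda,\alpha_i^\vee\rangle+\sum_{p\in X_i}\nu_p\,n(p),\qquad \iota(\eta)=[-h(\eta)\alpha_i]\,\eta .
\]
We have $h(A_p)=0$ for all $p\in X$, and $h([\alpha_i])=2$. So $\iota$ is an involutive automorphism which fixes every $A_p$. Put $\hat D_p=[n(p)\alpha_i]D_p$, so that $\hat D_pA_{p-1}^{-1}=\hat D_{p-1}$. For an $i$-positive $\eta$, define
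\[
\tau_i\eta=\iota(\eta)\prod_{a\text{ free zero of }\eta}\hat D_a .
\]
The weight of $\tau_i\eta$ is $s_i\lambda+L\alpha_i$, where $L$ is the total length of the strings of $\eta$.

On $X_i$, the map $\tau_i$ replaces each free zero $a$ by a pole at $a-1$. A free zero lies in no string, so the strings are unchanged, and the new poles give the towers $(-\infty,a-1]$. This operation is reversible. Hence $\tau_i$ is a bijection from $i$-positive to $i$-negative $\ell$-weights.

\begin{lemma}\label{thetarankone}
If $\eta$ is $i$-positive, then $\Theta_i\big(\eta\,\cN_{X_i}(\eta)\big)=\tau_i\eta\cdot\cN_{X_i}(\tau_i\eta)$, where $t_p=A_p^{-1}$.
\end{lemma}

\begin{proof}
A free zero contributes $\Theta_i\Psi_a=\Psi_aD_aS(-\infty,a-1)$. For a string, \eqref{DG} gives
\[
\frac{\Psi_b}{\Psi_c}S(b,c)=\frac{\Psi_b}{\Psi_cD_{c+1}}\sum_{r=b}^cu^{c-r}D_{r+1}
=\frac{\Psi_b}{\Psi_cD_{c+1}}\big(G_{c+1}-u^{c-b+1}G_b\big).
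\]
Under $\Theta_i$, the prefactor is multiplied by $G_bG_{c+1}$. Moreover $\Theta_iD_{r+1}=G_r^{-1}-uG_{r+1}^{-1}$, so the sum telescopes to $u^{b-c}G_b^{-1}-uG_{c+1}^{-1}$. Thus $\Theta_i$ multiplies the whole expression by $[(c-b)\alpha_i]$. We conclude by Lemma~\ref{rankone}.
\end{proof}

\subsection{The reflection theorem}

\begin{theorem}\label{reflection}
For every $i$-positive $\ell$-weight $\psi$,
\[
\Theta_i\,\chi_q(L(\psi))=\chi_q(L(\tau_i\psi)).
\]
\end{theorem}

\begin{proof}
Put $\psi'=\tau_i\psi$, and let $m_\ell$ be the number of its towers on the line $\ell$. We compare the expansions \eqref{expansion} of $\psi$ and $\psi'$, with the convention that $c_\bv=0$ for $\bv\notin\N^{(X)}$.

\emph{Step 1: matching the terms.} Choose a point $y_\ell$ on each line. Let $\eta$ be $i$-negative with $m_\ell$ towers on each $\ell$, and suppose that these towers $(-\infty,c]$ satisfy $c\ge y_\ell-1$. Let $T(\eta)$ be the sum of $\sum_{y_\ell\le p\le c}e_p$ over all towers. Then
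\begin{equation}\label{key}
\eta A^{-T(\eta)}=\iota(\tau_i^{-1}\eta)\prod_\ell\hat D_{y_\ell}^{\,m_\ell}.
\end{equation}
The difference $T(\eta)-T(\psi')$ does not depend on the choice of sufficiently low points $y_\ell$.

Apply \eqref{key} to $\eta$ and to $\psi'$, and use that $\iota$ fixes the $A_p$. We obtain a bijection $\bv\mapsto\bv'$ from the set of $\bv\in\Z^{(X)}$ with $\psi A^{-\bv}$ $i$-positive to the set of $\bv'\in\Z^{(X)}$ with $\psi'A^{-\bv'}$ $i$-negative. It satisfies
\begin{equation}\label{bij}
\tau_i(\psi A^{-\bv})=\psi'A^{-\bv'},\qquad \bv+T(\psi')=\bv'+T(\psi'A^{-\bv'}).
\end{equation}
By Lemmas~\ref{towers} and~\ref{thetarankone}, it remains to prove that $c_\bv(\psi)=c_{\bv'}(\psi')$.

\emph{Step 2: choosing a region.} Fix such a pair $\bv,\bv'$. Let $B$ be the part of $\supp\bv$ outside $X_i$. Consider the points of $X_i$ which lie in $\supp\bv\cup\supp\bv'$, or are zeros or poles of $\psi$, of $\psi'$, or of some $A_p$ with $p\in B$. They lie on finitely many lines, and only these lines are considered below. Take $y_\ell$ strictly below all these points, and so low that $D_{y_\ell}$ has no zero in $B$. Put
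\[
S=\{y_\ell\}_\ell,\qquad H=\bigcup_\ell\{p>y_\ell\},\qquad R=B\cup H\cup S.
\]

\emph{Step 3: the extreme part of $\cN_R(\psi')$.} Consider a term of \eqref{expansion} for $\psi'$, indexed by $\bu'\in\N^{(R)}$. By Lemma~\ref{towers}, $\eta=\psi'A^{-\bu'}$ is $i$-negative, with $m_\ell$ towers on $\ell$. Its zeros on $\ell$ lie above $y_\ell$, so its strings lie in $H$. Its poles on $\ell$ lie at or above $y_\ell-1$, and the pole at $y_\ell-1$ has order $u'_{y_\ell}$. Hence exactly $m_\ell-u'_{y_\ell}$ towers contain $y_\ell$.

By Lemma~\ref{rankone}, the truncation of this term to $R$ has degree $m_\ell$ in $t_{y_\ell}$. Its part of top degree in all these variables is $c_{\bu'}(\psi')\,t^{\bu'+T(\eta)}\cN_H(\tau_i^{-1}\eta)$. By \eqref{bij}, the part of $\cN_R(\psi')$ of degree $(m_\ell)$ on $S$ is therefore
\begin{equation}\label{face}
t^{T(\psi')}\sum_{\bu:\ \bu'\in\N^{(R)}}c_{\bu'}(\psi')\,t^{\bu}\cN_H(\psi A^{-\bu}).
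\end{equation}

\emph{Step 4: comparison.} By Lemma~\ref{basic}(4), \eqref{face} is the character of a simple $(B\cup H)$-module. Its terms involving no variable from $B$ come from $\cN_{X_i}(\psi')$, and the least of them is $t^{T(\psi')}$. So $T(\psi')$ is the lowest degree of this module, and \eqref{face} equals
\[
t^{T(\psi')}\cN_{B\cup H}(\psi'A^{-T(\psi')}).
\]
The $D_{y_\ell}$ have no zeros or poles in $B\cup H$. By \eqref{key} and locality,
\[
\cN_{B\cup H}(\psi'A^{-T(\psi')})=\cN_{B\cup H}(\psi)=\sum_{\bu\in\N^{(B\cup H)}}c_\bu(\psi)\,t^\bu\cN_H(\psi A^{-\bu}).
\]
By triangularity, the coefficients of this expansion agree with those in \eqref{face}. Taking $\bu=\bv$ gives $c_\bv(\psi)=c_{\bv'}(\psi')$.
\end{proof}

\section{Extended $Q\widetilde Q$-systems}\label{secQQ}

In this section we state the extended system and deduce it from Theorem~\ref{reflection}. The Cartan matrix is still an arbitrary symmetrizable one.

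\subsection{Formulation}
Define endomorphisms $T_i$ of the group of $\ell$-weights of weight zero by $T_i\Psi_p=\Psi_pD_p$ for $p\in X_i$, and $T_i\Psi_p=\Psi_p$ otherwise. This is the variant in \cite{FH3} of Chari's braid group action \cite{C}. By Lemma~\ref{ranktwo}, $T_w$ is well defined for $w\in W$. Put
\[
\Psi_{w,i,a}=T_w\Psi_{i,a},\qquad Q_{w,i,a}=\chi_q(L(\Psi_{w,i,a})).
\]
We have $Q_{ws_j,i,a}=Q_{w,i,a}$ for $j\neq i$. Also, $\Psi_{s_i,i,a}$ is the $\ell$-weight $\widetilde\Psi_{i,aq_i^{-2}}$ of \cite{FH1,W}. Write $\langle\beta,\varpi_i^\vee\rangle$ for the coefficient of $\alpha_i$ in a root $\beta$.

\begin{theorem}\label{QQ}
If $ws_i>w$, then for all $a\in\C^*$,
\begin{equation}\label{QQeq}
Q_{ws_i,i,aq_i}Q_{w,i,aq_i^{-1}}-[-w\alpha_i]\,Q_{ws_i,i,aq_i^{-1}}Q_{w,i,aq_i}
=\prod_{j\ne i}\ \prod_{s=0}^{-c_{ij}-1}Q_{w,j,aq_i^{c_{ij}+1+2s}} .
\end{equation}
For all $w$ and $i$, the usual character of $L(\Psi_{w,i,a})$ is
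\[
\gamma_{w,i}=\prod_{\beta\in\Delta_+\cap w\Delta_-}(1-[-\beta])^{\langle w^{-1}\beta,\varpi_i^\vee\rangle}.
\]
\end{theorem}

\begin{proof}
Suppose that $s_kw>w$. By Lemma~\ref{ranktwo}, $\Psi_{w,i,a}$ has no pole on $X_k$. It is thus $k$-positive, has no strings on $X_k$, and $\tau_k\Psi_{w,i,a}=T_k\Psi_{w,i,a}$. Theorem~\ref{reflection} gives
\begin{equation}\label{step}
Q_{w,i,a}\in\cE_k,\qquad Q_{s_kw,i,a}=\Theta_kQ_{w,i,a}.
\end{equation}
In particular, $Q_{e,i,a}=\Psi_{i,a}$ and $Q_{s_i,i,a}=\Psi_{i,a}G_{i,a}$. For $w=e$, \eqref{QQeq} is then the second identity in \eqref{DG}.

For $w\neq e$, write $w=s_kw'$ with $w'<w$. Then $w's_i>w'$ and $s_kw's_i>w's_i$. By \eqref{step}, the homomorphism $\Theta_k$ takes the relation for $(w',i)$ to the relation for $(w,i)$. This proves \eqref{QQeq} by induction.

The usual characters do not depend on $a$. By \eqref{QQeq}, they are determined by the recursion
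\[
\gamma_{ws_i,i}\,\gamma_{w,i}\,(1-[-w\alpha_i])=\prod_{j\ne i}\gamma_{w,j}^{-c_{ij}} .
\]
The stated products satisfy it. Indeed, passing from $w$ to $ws_i$ adds the single root $w\alpha_i$ to $\Delta_+\cap w\Delta_-$, and $\langle s_i\beta+\beta,\varpi_i^\vee\rangle=-\sum_{j\ne i}c_{ij}\langle\beta,\varpi_j^\vee\rangle$ for every root $\beta$.
\end{proof}

\begin{remark}
After division by $Q_{w,i,aq_i}Q_{w,i,aq_i^{-1}}$, equation \eqref{QQeq} is a first order difference equation for $Q_{ws_i,i,a}/Q_{w,i,a}$. Since $w\alpha_i>0$, iterating it gives a convergent series. So the system determines its solution, and the $Q_{w,i,a}$ are the formal $Q$-variables of \cite{FH3}, up to normalization.
\end{remark}

\subsection{$TQ$-relations}
On finite linear combinations of $\ell$-weights, define a homomorphism $\Theta_w$ with values in $\cE$ by $[\lambda]\mapsto[w\lambda]$ and $\Psi_{i,a}\mapsto Q_{w,i,a}$.

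\begin{theorem}\label{TQ}
If $L(\psi)$ is finite-dimensional, then $\Theta_w\chi_q(L(\psi))$ is the $q$-character of a simple module for every $w\in W$. If moreover $\psi$ is a product of $Y_{i,a}$'s, then $\chi_q(L(\psi))$ is unchanged by the substitution
\[
Y_{i,a}\mapsto[w\varpi_i]\,Q_{w,i,aq_i^{-1}}/Q_{w,i,aq_i}.
\]
\end{theorem}

\begin{proof}
Let $s_kw>w$. Each $Q_{w,i,a}$ lies in $\cE_k$ and has a single term in its top coset, so it is invertible in $\cE_k$. Hence $\Theta_w$ takes values in $\cE_k$, and $\Theta_{s_kw}=\Theta_k\Theta_w$ by \eqref{step}. If $\Theta_w\chi_q(L(\psi))=\chi_q(L(\eta))$, then $\eta$ is $k$-positive by Lemma~\ref{towers}, and Theorem~\ref{reflection} applies. This proves the first claim by induction. The second follows because $\tau_k$ fixes every product of $Y_{i,a}$'s.
\end{proof}

\section{Cluster monomials}\label{seccluster}

In this section $\g$ is of finite type. We recall the seeds of \cite{GHL1,GHL2}, and we prove that all their cluster monomials are simple.

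\subsection{The seeds}
For $r\in\Z$, put
\[
\uQ_{w,i,r}=\Big[-\frac{r}{2d_i}w\varpi_i+\frac12\sum_{\beta\in\Delta_+\cap w\Delta_-}\langle w^{-1}\beta,\varpi_i^\vee\rangle\beta\Big]\,Q_{w,i,q^r}.
\]
Given $ws_i>w$, abbreviate $d=d_i$, $x_r=\uQ_{w,i,r}$ and $\tilde x_r=\uQ_{ws_i,i,r}$. The weight factors are chosen so that \eqref{QQeq} becomes
\begin{equation}\label{QQnorm}
\tilde x_rx_{r-2d}=\tilde x_{r-2d}x_r+\Pi_r,\qquad
\Pi_r=\prod_{j\ne i}\ \prod_{s=0}^{-c_{ij}-1}\uQ_{w,j,r+d(c_{ij}+2s)} .
\end{equation}
The proof below applies to any choice of weight factors with this property.

For a vertex $k$ of a seed, let $\hat y_k$ be the product of the variables at the heads of the arrows leaving $k$, divided by the product of those at the tails of the arrows entering $k$. Let $\Gamma$ be a connected component of the quiver on $I\times\Z$ with arrows $(i,r)\to(j,r+b_{ij})$ for $b_{ij}\ne0$. The seed for $w=e$ is $\Gamma$, with the variable $\uQ_{e,i,r}$ at $(i,r)$. In this seed, $\hat y_{(i,r)}=A_{i,q^r}^{-1}$.

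Suppose that a seed $\Sigma$ has been constructed for a reduced word of $w$. Below some level, it is $\Gamma$ with the variables $\uQ_{w,j,r}$. Let $ws_i>w$, and let $(i,y)$ be a sufficiently low vertex. The seed $\Sigma(y)$ for $ws_i$ is defined as follows.
\begin{itemize}
\item The $d$ vertices $(i,r)$ with $y-2d<r\le y$ are called red. They keep their variables $x_r$.
\item Each red vertex $(i,r)$ gets a new green companion, which carries $\tilde x_r$. The vertices $(i,r)$ below the red ones now carry $\tilde x_r$.
\item The arrows at a red vertex $(i,r)$ and at its companion are prescribed by
\[
\hat y_{\rm red}=x_{r+2d}\,\tilde x_r/\Pi_{r+2d},\qquad \hat y_{\rm green}=\Pi_r/(x_r\tilde x_{r-2d}).
\]
\end{itemize}
All other arrows and variables are unchanged. These are the quivers of \cite[Section~3]{GHL2}. By \cite[Section~3.1]{GHL2}, mutation at the red vertices takes the quiver of $\Sigma(y)$ to that of $\Sigma(y+2d)$. By \eqref{QQnorm}, the same holds for the variables.

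All initial variables are invertible in $\cE$. By the Laurent phenomenon, every cluster monomial therefore defines an element of $\cE$. The conjecture of \cite{GHL1,GHL2} is the case $w=w_0$ of the following theorem.

\subsection{Simplicity}

\begin{theorem}\label{cluster}
For every $w\in W$, every cluster monomial of the seeds above is the $q$-character of a simple module.
\end{theorem}

\begin{proof}
We use induction on the length of $w$.

\emph{Step 0: the case $w=e$.} This case is known (see \cite{HL2,H2} and \cite[Section~9.2]{GHL1}), and we recall why. Remove from $\Gamma$ the vertices above some level, as in \cite{HL1}. Let $R$ be the complement in $X$ of the points $(i,q^r)$ corresponding to the removed vertices.

By \cite{HL1}, the resulting cluster algebra is the Grothendieck ring of a category $\mathcal C^-$ of finite-dimensional modules. The truncated $q$-character, given on simple modules by $\eta\,\cN_R(\eta)$, sends the initial variable at $(i,r)$ to $\uQ_{e,i,r}/\uQ_{e,i,r'}$, where $(i,r')$ is the lowest removed vertex on the same line. By \cite{KKOP}, all cluster monomials are classes of simple objects of $\mathcal C^-$.

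Now write a cluster monomial of $\Gamma$ as $\psi\,\mathsf F(A^{-1})$, where $\mathsf F$ is its $F$-polynomial. If the level is high enough, then $\mathsf F=\cN_R(\eta)$ for some $\eta$ such that $\eta/\psi$ has no zero or pole in $R$. By locality, $\mathsf F=\cN_R(\psi)$. Letting the level tend to $+\infty$ gives $\mathsf F=\cN(\psi)$.

\emph{Step 1: comparison with a cluster monomial of $\Sigma$.} Assume the theorem for $\Sigma$, and let $M$ be a cluster monomial of $\Sigma(y_0)$. Let $U_0$ be a finite set containing the vertices mutated to reach $M$ and the vertices of its factors.

Take $y\ll y_0$ with $y\equiv y_0\pmod{2d}$. The seed $\Sigma(y)$ is carried to $\Sigma(y_0)$ by mutations at the vertices $(i,r)$ with $y-2d<r\le y_0-2d$. Let $U$ be the union of $U_0$ with these vertices. Then $M$ is obtained from $\Sigma(y)$ by mutations inside $U$.

The set $U$ is also a set of vertices of $\Sigma$, with the same variables and the same full subquiver. The arrows between $U$ and its complement differ only at the red vertices. Let $M^\flat$ be the cluster monomial of $\Sigma$ given by the same mutations and the same exponents as $M$.

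For a Laurent polynomial in the variables of $\Sigma(y)$, let $\theta$ denote its evaluation with each green variable $\tilde x_r$ replaced by $\Pi_r/x_{r-2d}$. At a red vertex,
\[
\theta(\hat y_{(i,r)})=\frac{x_{r+2d}\,\Pi_r}{x_{r-2d}\,\Pi_{r+2d}}=\prod_{j\in I}\frac{\uQ_{w,j,r+b_{ij}}}{\uQ_{w,j,r-b_{ij}}},
\]
which is the variable $\hat y_{(i,r)}$ of $\Sigma$. At the other vertices of $U$, the variables $\hat y_k$ already agree. (Thus $\theta$ is a quasi-homomorphism in the sense of \cite{Fr}.)

We use the separation formula \cite[Corollary~6.3]{FZ}, with the vertices outside $U$ frozen. It writes a cluster monomial as $x^{\mathbf g}\mathsf F(\hat y)$ times a Laurent monomial in the frozen variables. The vector $\mathbf g\in\Z^U$ and the polynomial $\mathsf F$ depend only on the subquiver $U$. The exponent of a frozen variable depends only on $\mathsf F$ and on the arrows between its vertex and $U$. Hence
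\begin{equation}\label{flat}
\theta(M)=M^\flat Z,
\end{equation}
where $Z$ is a Laurent monomial in variables $\uQ_{w,j,r}$ with $|r-y|$ bounded independently of $y$.

\emph{Step 2: $\theta(M)$ tends to $M$.} The Laurent expansion of $\tilde x_r$ in $\Sigma(y)$, for $r>y$, is obtained from the green variables by the recursion
\[
\frac{\tilde x_r}{x_r}=\frac{\tilde x_{r-2d}}{x_{r-2d}}+\frac{\Pi_r}{x_rx_{r-2d}} .
\]
It follows that
\[
\theta(\tilde x_r)=\tilde x_r-\frac{\tilde x_{r_0-2d}}{x_{r_0-2d}}\,x_r,
\]
where $(i,r_0)$ is the red vertex with $r_0\equiv r\pmod{2d}$. The highest weight of the last fraction is $\frac{r_0}{2d}w\alpha_i$ plus a constant, and $w\alpha_i>0$.

Now $M$ is a fixed Laurent polynomial in finitely many variables of $\Sigma(y_0)$. Among these, only the $\tilde x_r$ are changed by $\theta$. So the maximal height of the weights occurring in $\theta(M)-M$ tends to $-\infty$ as $y\to-\infty$.

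\emph{Step 3: the limit is simple.} By induction, $M^\flat=\chi_q(L(\eta_y))$ for some $\eta_y$. Let $\zeta_y$ be the highest $\ell$-weight of $Z$. By \eqref{flat}, $\theta(M)$ is $\eta_y\zeta_y$ times a power series in the $A_p^{-1}$ with constant term $1$. In finite type the $A_p$ are algebraically independent, so we identify $A_p^{-1}$ with $t_p$.

We have $M\neq0$, because $M$ is a subtraction-free expression in series with nonnegative coefficients. By Step~2, $\psi=\eta_y\zeta_y$ is therefore independent of $y$ for $y\ll0$. Moreover, each coefficient of $M/\psi$ equals the corresponding coefficient of $\theta(M)/\psi$ for $y\ll0$.

Fix $\bv\in\N^{(X)}$ and let $R=\supp\bv$. The series $\cN(\Psi_{w,j,q^r})$ has finitely many terms of each degree, and changing $r$ translates its variables. So for $y\ll0$, the nonconstant terms of $Z/\zeta_y$ of degree at most $\sum_pv_p$ involve no point of $R$. Also, $\zeta_y$ has no zero or pole in $R$. The coefficient of $t^\bv$ in $\theta(M)/\psi$ is thus its coefficient in $\cN_R(\eta_y)$, and $\cN_R(\eta_y)=\cN_R(\psi)$ by locality. Hence $M=\psi\,\cN(\psi)=\chi_q(L(\psi))$.
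\end{proof}

\section{Borel subalgebras and twisted types}\label{sectwisted}

In this section we transfer the results to the Borel category $\cO$, whose simple modules we denote by $\Lb(\psi)$. In untwisted types, and for any symmetrizable $\g$, it is proved in \cite[Theorem~1.1]{HN}, building on \cite{N}, that
\begin{equation}\label{HNeq}
\chi_q(\Lb(\psi))=c\cdot\chi_q(L(\psi))
\end{equation}
for a usual character $c$. We prove the twisted counterpart.

\subsection{Relation with the untwisted types}
Let $\g$ be of type $A$, $D$ or $E$. Let $\sigma$ be a diagram automorphism of order $M$, and let $\omega$ be a primitive $M$th root of unity. The folding map is
\[
\pi(\psi)_i(z)=\prod_{r=0}^{M-1}\psi_{\sigma^r(i)}(\omega^rz).
\]
It satisfies $\pi\Psi_{\sigma(i),\omega a}=\pi\Psi_{i,a}$. Let $X^\sigma$ be the set of orbits of $(i,a)\mapsto(\sigma(i),\omega a)$ on $X$.

We use the category $\cO$ of the twisted Borel subalgebra $\mathcal U_q(\mathfrak b^\sigma)$, and the following facts from \cite{W}. The $q$-character $\chi_q^\sigma$ is a ring isomorphism from $K_0(\cO)$ onto the twisted analogue of $\cE$. The module $\Lb(\eta\eta')$ is a subquotient of $\Lb(\eta)\otimes\Lb(\eta')$. A vector of $\Lb(\eta)$ killed by all $x^+_{i,r}$, $r\ge0$, is a multiple of the highest weight vector.

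We also use the folding theorem of \cite{NW}, only for finite-dimensional modules. It states that if $\xi$ is a product of $Y_{i,a}$'s with $a\in q^\Z$, then the simple module $L^\sigma(\pi\xi)$ of the twisted quantum affine algebra has $q$-character $\pi\chi_q(L(\xi))$.

\begin{theorem}\label{borel}
If the zeros and poles of $\psi$ lie in $I\times q^\Z$, then
\[
\chi_q^\sigma(\Lb(\pi\psi))=c\cdot\pi\chi_q(L(\psi))
\]
for a usual character $c$ with constant term $1$.
\end{theorem}

\begin{proof}
Put $V=\Lb(\pi\psi)$. Fix a representative $i$ of each $\sigma$-orbit. Let $N_i=M$ if $\sigma(i)=i$, and $N_i=1$ otherwise. The operators $x_i^+(f)$ act on $V$ for $f\in\C[z^{N_i}]$, and the $x_i^-(f)$ act for $f\in z^{N_i}\C[z^{N_i}]$.

Commutation with $h_{i,N_i}$ multiplies $f$ by a nonzero multiple of $z^{N_i}$. As in Proposition~\ref{local}, these operators therefore split into local components. The components are now located at the points of $X^\sigma$ and at the extra points $(i,0)$. A component of $x_i^+$ at $p\in X^\sigma$ multiplies $\ell$-weights by $\pi A_p$, and the one at $(i,0)$ multiplies them by $\pi[\alpha_i]$. These elements are multiplicatively independent, as one sees from the pole of highest level in a product of $\pi A_p^{\pm1}$'s.

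Every nonzero vector can be raised to the highest weight space. So the $\ell$-weight decomposition reads $V=\bigoplus V_{\bv,\beta}$, where $V_{\bv,\beta}$ has $\ell$-weight $\pi(\psi A^{-\bv}[-\beta])$. Here $\bv\in\N^{(X^\sigma)}$, and $\beta$ is a nonnegative combination of the chosen $\alpha_i$.

The commutator $[x^+_{i,r},x^-_{j,s}]$ involves only $\phi^+$ when $r+s>0$. In particular $\phi^+_i(z)$ is rational on each weight space. For fixed $\beta$, the space $\bigoplus_\bv V_{\bv,\beta}$ is thus an $X^\sigma$-module in the sense of Definition~\ref{deflocal}, with $\pi A_p$ in place of $A_p$. We write $g^\sigma_{ji}$ for the components of $\pi A_{i,a}$. Likewise, each $L^\sigma(\pi\xi)$ is a simple $X^\sigma$-module. Lemma~\ref{basic}(1)--(3) holds in this setting with the same proofs, where $L_R(\eta)$ now denotes the simple $R$-module of highest $\ell$-weight $\eta$.

Let $n_\bv$ be the coefficient of $t^\bv$ in $\pi\cN(\psi)$. We must show that
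\[
\dim V_{\bv,\beta}=n_\bv\dim V_{0,\beta}.
\]
Fix $\bv$. Join each pole of $\psi$ to a very low zero, and each zero of $\psi$ to a very high pole. This gives a product $\xi$ of $Y_{i,a}$'s such that $\psi/\xi$ is a weight times a product of factors $\Psi_{j,q^r}^{\pm1}$ with $|r|$ as large as we like. By locality and \cite{NW}, $n_\bv=\dim L^\sigma(\pi\xi)_\bv$.

\emph{Lower bound.} Lemma~\ref{basic}(2),(3) with $R=\supp\bv$ gives $\dim V_{\bv,\beta}\ge n_\bv\dim V_{0,\beta}$.

\emph{Upper bound for $\beta=0$.} The module $V$ is a subquotient of the tensor product of $L^\sigma(\pi\xi)$, a one-dimensional module, and prefundamental modules $\Lb(\pi\Psi^{\pm1}_{j,q^r})$. For $|r|$ large, the terms of degree at most $\sum_pv_p$ in the normalized $q$-characters of the latter involve no point of $\supp\bv$. Hence $\dim V_{\bv,0}\le n_\bv$.

\emph{Upper bound in general.} Let $\mathfrak E$ be the space of formal words $E_{p_1}(f_1)\cdots E_{p_n}(f_n)$ with $\sum e_{p_k}=\bv$. Let $\mathfrak E_0$ be the analogous space of words of weight $\beta$ in the components at the points $(i,0)$. We truncate the jets at a high order, so that both spaces are finite-dimensional. Raising to the highest weight space, identified with $\C$, gives embeddings $V_{\bv,0}\subset\mathfrak E^*$ and $V_{0,\beta}\subset\mathfrak E_0^*$. For $v\in V_{\bv,\beta}$, define
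\[
B_v(\mathsf e,\mathsf e_0)=\mathsf e\,\mathsf e_0v,\qquad B'_v(\mathsf e,\mathsf e_0)=\mathsf e_0\,\mathsf ev .
\]
Then $B_v\in V_{\bv,0}\otimes\mathfrak E_0^*$ and $B_v'\in\mathfrak E^*\otimes V_{0,\beta}$.

The quadratic relation between $x_j^+(w)$ and $x_i^+(z)$ has polynomial coefficients which do not vanish at $w=0$, $z\ne0$. So a component at $(j,0)$ commutes with a component at a point of $X^\sigma$, up to multiplication of the test functions by the unit $g^\sigma_{ji}(w,z)^{\pm1}$. Every word can thus be reordered, and $v\mapsto B'_v$ is injective. Moreover, $B'_v$ is obtained from $B_v$ by multiplication by
\[
\prod_l\prod_kg^\sigma_{j_li_k}(w_l,z_k)^{\pm1},
\]
with a fixed sign. Here the $z_k$ are the variables of $\mathsf e$, and the $w_l$ are those of $\mathsf e_0$.

By \eqref{locrel}, multiplication by $\prod_kg^\sigma_{ji_k}(w,z_k)^{\pm1}$ acts on $V_{\bv,0}\subset\mathfrak E^*$ as the operator $(\phi_j(w)/\pi(\psi)_j(w))^{\mp1}$. Its Taylor coefficients at $w=0$ therefore preserve $V_{\bv,0}$. Consequently
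\[
B'_v\in(V_{\bv,0}\otimes\mathfrak E_0^*)\cap(\mathfrak E^*\otimes V_{0,\beta})=V_{\bv,0}\otimes V_{0,\beta}.
\]
This gives $\dim V_{\bv,\beta}\le n_\bv\dim V_{0,\beta}$ and completes the proof.
\end{proof}

Dividing by usual characters and using \eqref{HNeq}, we obtain
\[
\frac{\chi_q^\sigma(\Lb(\pi\psi))}{\chi(\Lb(\pi\psi))}=\frac{\pi\chi_q(\Lb(\psi))}{\pi\chi(\Lb(\psi))}.
\]
This is the identity conjectured in \cite[Section~4.5]{W}.

\subsection{$Q\widetilde Q$-systems in the category $\cO$}
For $w$ in the Weyl group of the simply-laced algebra $\g$, define
\[
\bQ_{w,i,a}=\pi(\gamma_{w,i})\,\frac{[\Lb(\pi\Psi_{w,i,a})]}{\chi(\Lb(\pi\Psi_{w,i,a}))}\in K_0(\cO).
\]
By symmetry, $\bQ_{\sigma w\sigma^{-1},\sigma(i),\omega a}=\bQ_{w,i,a}$.

\begin{corollary}\label{twistedQQ}
For every twisted quantum affine algebra, and whenever $ws_i>w$, we have in $K_0(\cO)$
\[
\bQ_{ws_i,i,aq}\bQ_{w,i,aq^{-1}}-\pi[-w\alpha_i]\,\bQ_{ws_i,i,aq^{-1}}\bQ_{w,i,aq}=\prod_{j:\,c_{ij}=-1}\bQ_{w,j,a}.
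\]
The folding of every cluster monomial of Section~\ref{seccluster} is the class of a simple object of $\cO$, divided by a usual character.

For every symmetrizable $\g$, the elements $\gamma_{w,i}[\Lb(\Psi_{w,i,a})]/\chi(\Lb(\Psi_{w,i,a}))$ satisfy \eqref{QQeq} in the untwisted Borel category.
\end{corollary}

\begin{proof}
By a spectral shift we may assume $a\in q^\Z$. Theorems~\ref{QQ} and~\ref{borel} give $\chi_q^\sigma(\bQ_{w,i,a})=\pi Q_{w,i,a}$, so the relation is the image of \eqref{QQeq} under $\pi$. The second claim follows from Theorems~\ref{cluster} and~\ref{borel}. The third follows from Theorem~\ref{QQ} and \eqref{HNeq}.
\end{proof}

In the notation of \cite{W}, we have $\bQ_{e,i,a}=Q_{\bar i,a}$ and $\bQ_{s_i,i,a}=[\alpha_{\bar i}/2]\widetilde Q_{\bar i,a}$ for the fixed representatives $i$. So the case $w=e$ is the main theorem of that paper, including type $A_{2n}^{(2)}$.

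\begin{example}
In type $A_2^{(2)}$, write $Q_a=\bQ_{e,1,a}$, so that $\bQ_{e,2,a}=Q_{-a}$. One finds $\Psi_{s_1s_2,2,a}=\Psi_{1,aq^{-3}}^{-1}$. Let $L^-_a$ be the negative prefundamental module, let $X_a=\Lb(\pi\widetilde\Psi_{1,a})$, and let $\alpha$ be the simple root. The relation for $(w,i)=(s_1,2)$ is
\[
[L^-_{aq^{-2}}]\,Q_{-aq^{-1}}-[-2\alpha]\,[L^-_{aq^{-4}}]\,Q_{-aq}=[X_{aq^{-2}}].
\]
It agrees with the explicit $q$-characters in \cite[Appendix~B]{W}.
\end{example}

\appendix
\section{A calculation in rank two}\label{app}

Statements of the following kind go back to \cite{C} in finite type; see \cite{FM} for related results in general type. We give a proof for the operators that we use.

\begin{lemma}\label{ranktwo}
The $T_i$ satisfy the braid relations. If $s_kw>w$, then $T_w\Psi_{i,a}$ has no pole on $X_k$.
\end{lemma}

\begin{proof}
Write $\Psi_{j,aq^n}$ additively as $u^n\varepsilon_j$. Put $u_j=u^{d_j}$ and $[n]_u=(u^n-u^{-n})/(u-u^{-1})$. Then
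\[
T_j\varepsilon_j=-u_j^{-2}\varepsilon_j+u_j^{-1}\sum_{l\ne j}[-c_{jl}]_{u_j}\varepsilon_l .
\]
Take two nodes $1,2$, and let $m$ be the order of $s_1s_2$. Let $(i_1,i_2,\dots)=(1,2,1,\dots)$. Let $p_n$ be $u_{i_1}\cdots u_{i_n}$ times the coefficient of $\varepsilon_{i_{n+1}}$ in $T_{i_n}\cdots T_{i_1}\varepsilon_1$. Put
\[
\mathsf a=[-c_{12}]_{u_1},\qquad \mathsf b=[-c_{21}]_{u_2},\qquad \kappa=u_2/u_1,\qquad \delta=\mathsf{ab}-\kappa-\kappa^{-1}.
\]
Then $p_{-1}=0$, $p_0=1$, and
\[
p_{2n+1}=\mathsf ap_{2n}-\kappa^{-1}p_{2n-1},\qquad p_{2n+2}=\mathsf bp_{2n+1}-\kappa p_{2n}.
\]
Hence $p_{2n+1}=\mathsf aU_n$ and $p_{2n}=U_n+\kappa^{-1}U_{n-1}$, where $\sum_{n\ge0}U_nz^n=(1-\delta z+z^2)^{-1}$ and $U_{-1}=0$.

We claim that $p_n\in\N[u^{\pm1}]$ for $n<m$, and that $p_{m-1}=0$ if $m<\infty$. If $c_{12}=0$, then $p_1=0$. If $\{c_{12},c_{21}\}=\{-1,-r\}$, then $\delta=[r-2]_{u'}$, where $u'$ is the parameter $u_j$ of a node with smallest $d_j$. For $r=1,2,3$, the sequences $(p_0,\dots,p_{m-1})$ are respectively
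\[
(1,\mathsf a,0),\qquad(1,\mathsf a,\kappa^{-1},0),\qquad(1,\mathsf a,1+\kappa^{-1},\mathsf a,\kappa^{-1},0).
\]
In all remaining cases, $\delta=\mu+\mu^{-1}+\nu$ with $\mu$ a power of $u$ and $\nu\in\N[u^{\pm1}]$. This is clear for $r\ge4$. If both entries are at most $-2$, the four products of the extreme terms of $\mathsf a$ and $\mathsf b$ are $\kappa^{\pm1}$ and such a pair $\mu^{\pm1}$. Then
\[
\sum_nU_nz^n=\sum_{l\ge0}\frac{(\nu z)^l}{\big((1-\mu z)(1-\mu^{-1}z)\big)^{l+1}}
\]
has nonnegative coefficients. This proves the claim.

Suppose $m<\infty$. Since $T_2\varepsilon_1=\varepsilon_1$, the two sides of the braid relation agree on $\varepsilon_1$ exactly when $T_{i_m}$ fixes $T_{i_{m-1}}\cdots T_{i_1}\varepsilon_1$. This holds because $p_{m-1}=0$. The same argument applies to $\varepsilon_2$, and the other $\varepsilon_l$ are fixed by both sides.

For the second assertion we use the standard reduction to rank two, by induction on the length of $w\ne e$. Choose $l$ with $s_lw<w$; then $l\neq k$. Write $w=w_1w_2$, where $w_1\in\langle s_k,s_l\rangle$ and $w_2$ is minimal in $\langle s_k,s_l\rangle w$. By induction, the coefficients of $\varepsilon_k$ and $\varepsilon_l$ in $T_{w_2}\varepsilon_i$ lie in $\N[u^{\pm1}]$. Since $s_kw_1>w_1$, the coefficients of $\varepsilon_k$ in $T_{w_1}\varepsilon_k$ and in $T_{w_1}\varepsilon_l$ are either zero or monomial multiples of some $p_n$ with $n<m$. The other $\varepsilon_j$ are fixed by $T_{w_1}$. So the coefficient of $\varepsilon_k$ in $T_w\varepsilon_i$ lies in $\N[u^{\pm1}]$.
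\end{proof}

\end{document}
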